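\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{a4wide}
\usepackage{enumitem}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fR}{\mathfrak{R}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
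\newtheorem{remark}[theorem]{Remark}

\title[Unbounded $n$-ranks in degrees prime to $n$]{On the unboundedness of $n$-ranks of class groups in degrees prime to $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every integer $n>1$ we find degrees prime to $n$ in which the $n$-rank of the class group is unbounded, such as degree $10$ for $n=3$ and degree $15$ for $n=2$. This settles the first coprime cases of a folklore conjecture, over every base field. The degree may also be taken to be a power of any prime not dividing $n$. The proofs rest on a form of genus theory which applies to primes whose ramification indices have no common factor.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Class groups of large rank in a fixed degree}
Let $n>1$ be an integer. The $n$-rank $\rk_n A$ of a finite abelian group $A$ is the largest $r$ for which $A$ has a subgroup isomorphic to $(\Z/n\Z)^r$. In his theory of genera, Gauss found that the $2$-rank of the class group $\Cl(K)$ of a quadratic field $K$ grows with the number of ramified primes. It is widely believed that large ranks occur for every $n$ and in every degree (see Conjecture~1.2 of \cite{BG} and Conjecture~1.1 of \cite{GL2}).

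\begin{conjecture}\label{conj}
Let $k$ be a number field and let $n,d>1$. Then $\rk_n\Cl(K)$ is unbounded as $K$ runs through the extensions of $k$ of degree $d$.
\end{conjecture}

Brumer \cite{Brumer} and Roquette and Zassenhaus \cite{RZ} extended Gauss' result by using primes which become $n$-th powers in $K$ (see also \cite{CS}). Their method gives the conjecture whenever $n\mid d$. If $d$ is prime to $n$, then no such primes exist, and the known constructions yield a bounded rank for each pair $(n,d)$. Over $\Q$, Yamamoto \cite{Yamamoto} obtained $n$-rank at least $2$ for imaginary quadratic fields, and Nakano \cite{Nakano} obtained $n$-rank at least $r_2+1$ for fields of any degree with $r_2$ complex places. Geometric methods were developed in \cite{BG,GL1,Levin}. For small $n$ and $d$ one can do better: there are infinitely many quadratic fields of $5$-rank at least $3$ \cite{Mestre} and of $3$-rank at least $5$ \cite{LYW}, and infinitely many cubic fields of $2$-rank at least $11$ \cite{GL2}. However, as is pointed out in both \cite{BG} and \cite{GL2}, Conjecture~\ref{conj} was not known for any pair of coprime integers $n$ and $d$.

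We prove it for infinitely many such pairs, for each $n$. Let $D_K$ be the discriminant of $K$, and put
\[
n^*:=\begin{cases} n&\text{if $n$ is odd},\\ 2n&\text{if $n$ is even}.\end{cases}
\]

\begin{theorem}\label{thm main}
Let $N>2$ satisfy $N\equiv 2\pmod{n^*}$, and let $d$ be a positive multiple of $\binom N2$. For every number field $k$ there are a constant $c>0$ and infinitely many extensions $K/k$ of degree $d$, in which all real places split completely, such that
\[
\rk_n\Cl(K)\geq c\,\frac{\log|D_K|}{\log\log|D_K|}.
\]
\end{theorem}

Note that $\binom N2=1+\frac12(N-2)(N+1)\equiv1\pmod n$. Hence Conjecture~\ref{conj} holds for a positive proportion of the degrees prime to $n$. We deduce Theorem~\ref{thm main} from an explicit inequality. Suppose that $L/k$ has degree $N$ and that its Galois closure has group $S_N$. We call the fixed field of $S_2\times S_{N-2}$ the \emph{pair field} of $L/k$. It has degree $\binom N2$ over $k$. Let $s(K)$ be the number of archimedean places of $K$.

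\begin{theorem}\label{thm pairs}
Let $L/k$ be an extension of degree $N\geq5$ whose Galois closure has group $S_N$, and let $K$ be its pair field. Suppose that $t$ distinct primes $\fq$ of $k$ factor as
\begin{align}\label{eq type}
\fq\OO_L=\fq'\fq''\fa^{n^*},
\end{align}
where $\fq'\neq\fq''$ are primes of residue degree one over $\fq$ and $\fa$ is an integral ideal prime to $\fq'\fq''$. Then
\[
\rk_n\Cl(K)\geq t-s(K).
\]
\end{theorem}

\begin{remark}\
\begin{enumerate}[leftmargin=*]
\item A prime as in \eqref{eq type} has an unramified factor of degree one in $K$. Thus it makes no contribution to the bounds of \cite{Brumer,CS,RZ}.
\item Brumer and Silverman \cite{BS} asked whether $\rk_p\Cl(K)\ll\log|D_K|/\log\log|D_K|$ holds for a fixed prime $p$ and a fixed degree. If it does, then Theorem~\ref{thm main} is optimal up to the value of $c$.
\end{enumerate}
\end{remark}

\begin{example}
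The smallest degree supplied by Theorem~\ref{thm main} is $d=\binom{n^*+2}{2}$. Its first values are as follows.
\[
\begin{array}{c|c|c|c|c|c|c|c|c|c|c}
n&2&3&4&5&6&7&8&9&10&11\\ \hline\hline
d&15&10&45&21&91&36&153&55&231&78
\end{array}
\]
For $n=3$ the fields are easy to write down. If $Q>1$ is a product of $t$ distinct odd primes, then a root of
\begin{align}\label{eq RQ}
R_Q(x):=x^4\left(x^2-1\right)^3-Q\left(11x^5-4x^3+x\right)-Q^2
\end{align}
generates a field of degree $10$ over $\Q$ whose class group has $3$-rank at least $t-6$. This is shown in Section~\ref{sec example}.
\end{example}

\subsection{Degrees which are prime powers}
A second construction, which uses solvable groups, shows that the degree can be supported on any one prime not dividing $n$.

\begin{theorem}\label{thm powers}
Let $\ell$ be a prime, let $f\geq1$ satisfy $\ell^f\equiv1\pmod n$, and let $d$ be a positive multiple of $\ell^{2f+1}$. Then, for every number field $k$, the rank $\rk_n\Cl(K)$ is unbounded among the extensions $K/k$ of degree $d$ in which all real places split completely.
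\end{theorem}

In particular, Conjecture~\ref{conj} holds in degree $a^{2\varphi(n)+1}$ for every $a>1$ prime to $n$, where $\varphi$ is Euler's function. For instance, the $3$-rank is unbounded in degree $32$, and the $2$-rank is unbounded in every odd degree which is not cube-free.

\subsection{A general lower bound from ramified primes}\label{sec intro general}
Both constructions are instances of one inequality, which we state next. Let $K/k$ be an extension of number fields, let $\Omega/k$ be a finite Galois extension containing $K$, and put $G:=\Gal(\Omega/k)$. The group $G$ acts on the set $X$ of $k$-embeddings of $K$ into $\Omega$. We extend functions on $X$ linearly to $\Q[X]$.

Fix a $\Z[G]$-submodule $W\subseteq\Z[X]$. Let $\fq$ be a prime of $k$, and let $\fQ$ be a prime of $\Omega$ above it, with decomposition group $D$ and inertia group $I$. We say that $\fq$ is \emph{$(W,n)$-ramified} if, for some choice of $\fQ$, there are a $D$-invariant function $w\colon X\to\Q$ and an element $\lambda\in\Z[X]$ such that
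\begin{enumerate}[label=(R\arabic*)]
\item $|Ix|\,w(x)\in\Z$ for all $x\in X$, where $Ix$ is the $I$-orbit of $x$;
\item $w(\mu)=0$ for all $\mu\in W$;
\item $g\lambda-\lambda\in W$ for all $g\in I$;
\item the denominator of $w(\lambda)$, in lowest terms, is divisible by $n$.
\end{enumerate}
These conditions only involve the action of $G$, $D$, and $I$ on $X$.

\begin{theorem}\label{thm general}
Suppose that $W$ is generated by $\nu$ elements over $\Z[G]$ and that $t$ distinct primes of $k$ are $(W,n)$-ramified. Then
\[
\rk_n\Cl(K)\geq t-s(K)+1-\nu.
\]
\end{theorem}

\begin{remark}\
\begin{enumerate}[leftmargin=*]
\item Let $W$ consist of the elements of degree zero. If $\fq\OO_K$ is an $n$-th power, then we may take $w=\frac1n$ and any $\lambda\in X$. This is the situation of \cite{Brumer,RZ}, and our proof is a generalization of the classical argument with ambiguous ideals. In effect, we replace $\mathbb{G}_m$ by another subtorus of the Weil restriction of $\mathbb{G}_m$ from $K$ to $k$. For a related extension of the ambiguous class number formula to tori, see Gonz\'alez-Avil\'es \cite{GA}.
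\item For $G=A_5$ the subfields of $\Omega$ of degrees $5$, $6$, and $10$ satisfy $\zeta_{K_{10}}\zeta_k=\zeta_{K_5}\zeta_{K_6}$. So Brauer's class number relations \cite{Brauer}, together with \cite{RZ} applied to $K_6$, already show that the class number of $K_{10}$ can be divisible by a large power of $3$. This gives no information on the rank.
\item Conjecture~\ref{conj} remains open in general, and our method does not reach quadratic fields with $n$ odd. More generally, if $G$ is doubly transitive on $X$ and $n\nmid d:=|X|$, then no prime is $(W,n)$-ramified. Indeed, the equivariant projection $\pi$ onto $W\otimes\Q$ then has entries in $\frac1d\Z$. By (R3) the element $d(1-\pi)\lambda\in\Z[X]$ is $I$-invariant, so (R1) and (R2) give $d\,w(\lambda)\in\Z$.
\end{enumerate}
\end{remark}

\subsection{Outline of the proof of Theorem~\ref{thm pairs}}
Here is the argument for pair fields, with $n$ odd. The conjugates of $\beta\in K^\times$ are indexed by pairs, and we denote them by $\beta_{ij}$. Given $\fq$ as in \eqref{eq type} and $\fQ\mid\fq$, number the embeddings of $L$ so that the first two correspond to $\fq'$ and $\fq''$. The ramification allows us to choose an ideal $\fb_\fq$ of $K$ whose conjugates have valuation $\frac1n$ at the pairs $\{1,j\}$ and $-\frac1n$ at the pairs $\{2,j\}$, for $j\geq3$, and valuation $0$ at all other pairs.

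Suppose that $\prod_\fq\fb_\fq^{a_\fq}=(\beta)$. Then the quotient
\[
\frac{\beta_{13}\beta_{24}}{\beta_{23}\beta_{14}}
\]
is a unit. The units which arise lie in a group with a bounded number of generators. Hence, after imposing a bounded number of conditions on the exponents $a_\fq$, we may assume that this quotient and its conjugates are equal to $1$. In that case $\beta_{12}\beta_{13}/\beta_{23}$ is fixed by the inertia group of $\fQ$, so its valuation is an integer. This valuation is $2a_\fq/n$, and therefore $n\mid a_\fq$. It follows that the classes of the $\fb_\fq$ satisfy only a bounded number of independent relations modulo $n$.

\subsection{Organization of the paper}
Section~\ref{sec prelim} collects some facts on ranks, ideals, and discriminants. Theorem~\ref{thm general} is proved in Section~\ref{sec general}. We apply it to symmetric groups in Section~\ref{sec pairs}, which gives Theorem~\ref{thm main} and Theorem~\ref{thm pairs}, and to Heisenberg groups in Section~\ref{sec powers}, which gives Theorem~\ref{thm powers}. Section~\ref{sec example} treats the polynomials \eqref{eq RQ}.

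\section{Preliminaries}\label{sec prelim}

\subsection{Ranks of finite abelian groups}
Every quotient of a finite abelian group is isomorphic to a subgroup. Hence the $n$-rank does not increase on passing to subgroups or to quotients.

\begin{lemma}\label{lem rank}
Let $R\subseteq\Z^t$ have finite index. If the image of $R$ in $(\Z/n\Z)^t$ is generated by $u$ elements, then $\rk_n(\Z^t/R)\geq t-u$.
\end{lemma}

\begin{proof}
We may assume that $u<t$. Lift the generators to $\Z^t$. By the theory of elementary divisors, there is a basis $e_1,\dots,e_t$ of $\Z^t$ such that the lifts lie in the span of $e_1,\dots,e_u$. The last $t-u$ coordinates define a surjection $\Z^t/R\to(\Z/n\Z)^{t-u}$.
\end{proof}

\subsection{Ideals and embeddings}\label{sec ideals}
We keep the notation of Section~\ref{sec intro general}. For $\mu=\sum_x\mu_xx\in\Z[X]$, an element $\beta\in K^\times$, and a fractional ideal $\fb$ of $K$, put
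\[
\beta^\mu:=\prod_{x\in X}x(\beta)^{\mu_x},\qquad \fb^\mu:=\prod_{x\in X}\left(x(\fb)\OO_\Omega\right)^{\mu_x}.
\]
Then $g(\beta^\mu)=\beta^{g\mu}$ and $g(\fb^\mu)=\fb^{g\mu}$ for $g\in G$. We normalize the valuation $v_\fQ$ of $\Omega$ by $v_\fQ(k^\times)=\Z$. With this normalization, $v_\fQ$ takes integer values on the nonzero elements of the inertia field $\Omega^I$.

The map $x\mapsto x^{-1}(\fQ)$ identifies the $D$-orbits on $X$ with the primes of $K$ above $\fq$. The prime $x^{-1}(\fQ)$ has ramification index $|Ix|$ and local degree $|Dx|$ over $\fq$. In particular,
\begin{align}\label{eq valuation}
v_\fQ\left(\fb^x\right)=\frac{\ord_{x^{-1}(\fQ)}(\fb)}{|Ix|}.
\end{align}

\subsection{Enlarging the degree}
The following standard lemma allows us to pass from a degree to its multiples.

\begin{lemma}\label{lem multiple}
Let $e\geq1$ and let $r$ be a prime. There is a totally real field $F$ of degree $e$ such that
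\[
[KF:K]=e,\qquad \rk_n\Cl(KF)\geq\rk_n\Cl(K)
\]
for every number field $K$ in which $r$ is unramified.
\end{lemma}

\begin{proof}
The polynomial $r+\prod_{j=1}^e(x-jAr^2)$ is Eisenstein at $r$, and it has $e$ real roots if the integer $A$ is large. Let $F$ be generated by one of them. The polynomial remains Eisenstein at the primes of $K$ above $r$. Hence $KF/K$ has degree $e$ and is totally ramified at these primes. It is therefore linearly disjoint from the Hilbert class field of $K$, and the norm $\Cl(KF)\to\Cl(K)$ is surjective by class field theory.
\end{proof}

\subsection{Discriminants}
If a prime $\fp$ of a number field $K$ has ramification index $e$ over $\Q$, then its exponent in the different is at most $e-1+\ord_\fp(e)$ (see Chapter~III, \S6 of \cite{Serre}). Writing $\delta:=[K:\Q]$, we get $\ord_p(D_K)\leq\delta(1+\log_2\delta)\leq\delta^2$ for every prime $p$. Thus, if every prime ramified in $K$ divides the positive integer $B$, then
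\begin{align}\label{eq disc}
\log|D_K|\leq[K:\Q]^2\log B.
\end{align}

\section{Proof of Theorem~\ref{thm general}}\label{sec general}

We first attach an ideal of $K$ to a $(W,n)$-ramified prime.

\begin{lemma}\label{lem ideal}
Let $w$ be a $D$-invariant function satisfying \textup{(R1)} and \textup{(R2)}. There is a fractional ideal $\fb$ of $K$, supported above $\fq$, such that $v_\fQ(\fb^\mu)=w(\mu)$ for all $\mu\in\Z[X]$. For $\mu\in W$ we have $\fb^\mu=\OO_\Omega$.
\end{lemma}

\begin{proof}
Since $I$ is normal in $D$, the integer $|Ix|\,w(x)$ depends only on the $D$-orbit of $x$. We take it as the exponent of $x^{-1}(\fQ)$ in $\fb$. The first claim then follows from \eqref{eq valuation}. For $\mu\in W$ and $g\in G$ we have $g\mu\in W$, and hence
\[
v_{g^{-1}\fQ}\left(\fb^\mu\right)=v_\fQ\left(\fb^{g\mu}\right)=w(g\mu)=0.
\]
This proves the second claim, because $G$ is transitive on the primes above $\fq$.
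\end{proof}

The constant in Theorem~\ref{thm general} comes from the following group of units.

\begin{lemma}\label{lem units}
The abelian group $U:=\Hom_G(W,\OO_\Omega^\times)$ is generated by $s(K)-1+\nu$ elements.
\end{lemma}

\begin{proof}
The group $U$ is finitely generated, and $U\otimes\Q=\Hom_G(W\otimes\Q,\OO_\Omega^\times\otimes\Q)$. By Maschke's Theorem, $W\otimes\Q$ is a direct summand of $\Q[X]$. Hence $U\otimes\Q$ is a direct summand of
\[
\Hom_G\left(\Q[X],\OO_\Omega^\times\otimes\Q\right)\cong\left(\OO_\Omega^\times\otimes\Q\right)^{\Gal(\Omega/K)}=\OO_K^\times\otimes\Q,
\]
which has dimension $s(K)-1$. Evaluation at the generators of $W$ embeds the torsion subgroup of $U$ into a product of $\nu$ copies of the cyclic group of roots of unity in $\Omega$. So the torsion subgroup is generated by $\nu$ elements.
\end{proof}

With these two lemmas we can bound the relations between the ideal classes.

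\begin{proof}[Proof of Theorem~\ref{thm general}]
Let $\fq_1,\dots,\fq_t$ be the given primes, with data $\fQ_i$, $I_i$, $w_i$, and $\lambda_i$, and let $\fb_i$ be the ideals from Lemma~\ref{lem ideal}. Put
\[
R:=\left\{a\in\Z^t:\ \fb_1^{a_1}\cdots\fb_t^{a_t}\text{ is principal}\right\},
\]
so that $\Z^t/R$ is isomorphic to a subgroup of $\Cl(K)$. Since $R$ is free, there is a homomorphism $R\to K^\times$, $a\mapsto\beta_a$, with $(\beta_a)=\fb_1^{a_1}\cdots\fb_t^{a_t}$. By Lemma~\ref{lem ideal}, the number $\beta_a^\mu$ is a unit for every $\mu\in W$. We obtain a homomorphism
\[
R\to U,\qquad a\mapsto\left(\mu\mapsto\beta_a^\mu\right),
\]
whose kernel we call $R_0$.

We claim that $R_0\subseteq n\Z^t$. Let $a\in R_0$ and $1\leq i\leq t$, and put $\gamma:=\beta_a^{\lambda_i}$. For $g\in I_i$, condition (R3) gives
\[
\frac{g(\gamma)}{\gamma}=\beta_a^{g\lambda_i-\lambda_i}=1.
\]
Thus $\gamma$ lies in the inertia field of $\fQ_i$, and $v_{\fQ_i}(\gamma)\in\Z$. On the other hand, the ideals $\fb_j$ with $j\neq i$ are prime to $\fq_i$, so Lemma~\ref{lem ideal} shows that
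\[
v_{\fQ_i}(\gamma)=a_i\,w_i(\lambda_i).
\]
By (R4) we conclude that $n\mid a_i$, as claimed.

It follows that the image of $R$ in $(\Z/n\Z)^t$ is a quotient of $R/R_0$, which is a subgroup of $U$. By Lemma~\ref{lem units}, this image is generated by $s(K)-1+\nu$ elements. Lemma~\ref{lem rank} now gives the theorem.
\end{proof}

\section{Proofs of Theorem~\ref{thm main} and Theorem~\ref{thm pairs}}\label{sec pairs}

\subsection{Ramification in the pair field}
We begin by checking conditions (R1)--(R4) for the primes in \eqref{eq type}.

\begin{proof}[Proof of Theorem~\ref{thm pairs}]
Let $\Omega$ be the Galois closure of $L/k$. Then $G$ is the symmetric group on the $N$ embeddings of $L$ into $\Omega$ over $k$, and $X$ is the set of unordered pairs of these embeddings. Let $W$ be spanned by the elements
\begin{align}\label{eq quadrilateral}
\{a,c\}-\{b,c\}+\{b,e\}-\{a,e\}
\end{align}
with $a,b,c,e$ distinct. They form a single $G$-orbit, so we may take $\nu=1$. Note that $W$ does not depend on a numbering of the embeddings.

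Let $\fq$ satisfy \eqref{eq type} and let $\fQ\mid\fq$. By Section~\ref{sec ideals}, applied to $L$, we can number the embeddings so that $D$ fixes $1$ and $2$, and so that every $I$-orbit on $\{3,\dots,N\}$ has length divisible by $n^*$. Put $y_1:=1$, $y_2:=-1$, and $y_j:=0$ for $j\geq3$. We define
\[
w(\{i,j\}):=\frac{y_i+y_j}{n^*},\qquad \lambda:=\{1,2\}+\{1,3\}-\{2,3\}.
\]
The function $w$ is $D$-invariant. It is nonzero only on the pairs $\{1,j\}$ and $\{2,j\}$ with $j\geq3$. The $I$-orbit of such a pair has length $|Ij|$, which gives (R1). The function $w$ vanishes on \eqref{eq quadrilateral}, which gives (R2). For $g\in I$ we have
\[
\lambda-g\lambda=\{1,3\}-\{2,3\}+\{2,g(3)\}-\{1,g(3)\}.
\]
This is zero or of the form \eqref{eq quadrilateral}, so (R3) holds. Finally, $w(\lambda)=2/n^*$ has denominator $n$. Hence $\fq$ is $(W,n)$-ramified, and we can apply Theorem~\ref{thm general}.
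\end{proof}

\subsection{Construction of the fields}
It remains to find extensions $L/k$ with many primes of type \eqref{eq type} and with controlled discriminant.

\begin{proof}[Proof of Theorem~\ref{thm main}]
Since $n^*\geq3$, we have $N\geq5$. Write $d=e\binom N2$. Implied constants in this proof may depend on $k$, $N$, and $e$.

Fix three distinct primes $r_1,r_2,r_3>N$ which split completely in $k$, and put $M:=r_1r_2r_3$. Fix a monic polynomial $h_0\in\Z[x]$ of degree $N$ whose reductions modulo $r_1$, $r_2$, and $r_3$ are separable, with irreducible factors of degrees
\begin{align}\label{eq cycle types}
(N),\qquad(N-1,1),\qquad(2,1,\dots,1),
\end{align}
respectively.

Let $t\geq2$, and let $Q$ be the product of the first $t$ primes not dividing $2MD_k$. By Chebyshev's estimates, $\log Q\ll t\log t$. Choose $h\in\Z[x]$ of degree less than $N$, with coefficients in $[0,MQ^2)$, such that
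\[
x^N+h(x)\equiv h_0(x)\pmod M,\qquad x^N+h(x)\equiv x^{N-2}\left(x^2-1\right)+Q\pmod{Q^2}.
\]
For a positive integer $C$ put $A:=CMQ^2$ and
\[
P(x):=\prod_{j=1}^N(x-jA)+h(x).
\]
Then $P\equiv x^N+h\pmod{MQ^2}$. The coefficients of $A^{-N}P(Ax)$ differ from those of $\prod_{j=1}^N(x-j)$ by at most $1/C$. We can therefore fix $C$, depending only on $N$, such that $P$ has $N$ distinct real roots, all of size $O(A)$. In particular,
\begin{align}\label{eq disc P}
\log|\operatorname{disc}(P)|\ll\log Q\ll t\log t.
\end{align}

Let $L$ be obtained by adjoining a root of $P$ to $k$. As the $r_j$ split completely in $k$, the Galois group of $P$ over $k$ contains permutations with the cycle types \eqref{eq cycle types}. It is thus doubly transitive and contains a transposition, so it equals $S_N$.

Let $\fq$ be a prime of $k$ dividing $Q$. It is odd and unramified over $\Q$. By Hensel's Lemma, $P$ factors over $k_\fq$ as
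\[
P(x)=(x-a)(x-b)P_1(x),\qquad a\equiv1,\quad b\equiv-1,\quad P_1\equiv x^{N-2}\pmod\fq.
\]
Since $\ord_\fq(P(0))=1$, the polynomial $P_1$ is Eisenstein. Its degree is divisible by $n^*$, so $\fq$ satisfies \eqref{eq type}. Theorem~\ref{thm pairs} shows that the pair field $K_0$ of $L/k$ has
\[
\rk_n\Cl(K_0)\geq t-\binom N2[k:\Q].
\]

Let $F$ be the field of Lemma~\ref{lem multiple} for $e$ and $r=r_1$. It does not depend on $t$. The prime $r_1$ is unramified in $K_0$, so $K:=K_0F$ has degree $d$ over $k$ and satisfies $\rk_n\Cl(K)\geq t-O(1)$. The real places of $k$ split completely in $K$, because $F$ is totally real and all roots of $P$ are real. Every prime ramified in $K$ divides $D_kD_F\operatorname{disc}(P)$, so \eqref{eq disc} and \eqref{eq disc P} give
\[
\log|D_K|\ll t\log t.
\]
As $t\to\infty$ the rank tends to infinity, and hence so does $|D_K|$. The last estimate then implies that $t\gg\log|D_K|/\log\log|D_K|$, which proves the theorem.
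\end{proof}

\section{Proof of Theorem~\ref{thm powers}}\label{sec powers}

\subsection{The group}
Let $\F$ be the field with $\ell^f$ elements, let $\Tr\colon\F\to\F_\ell$ be the trace, and fix $\zeta\in\F^\times$ of order $n$. Let $\Gamma:=\F\times\F\times\F_\ell$ be the Heisenberg group, with multiplication
\[
(x,y,z)(x',y',z'):=\left(x+x',\,y+y',\,z+z'+\Tr(xy')\right).
\]
The map $\sigma(x,y,z):=(\zeta x,\zeta^{-1}y,z)$ is an automorphism of $\Gamma$ of order $n$. We put
\[
G:=\Gamma\rtimes\langle\sigma\rangle,\qquad X:=G/\langle\sigma\rangle.
\]
We identify $X$ with $\Gamma$. Then $\Gamma$ acts by left multiplication and $\sigma$ acts as the above automorphism.

\begin{lemma}\label{lem heisenberg}
There are a cyclic $\Z[G]$-submodule $W\subseteq\Z[X]$, a $\sigma$-invariant function $w\colon X\to\Q$, and an element $\lambda\in\Z[X]$ which satisfy \textup{(R1)--(R4)} for $I=\langle\sigma\rangle$.
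\end{lemma}

\begin{proof}
For $\xi\in\langle\zeta\rangle$, $x\in\F$, and $c\in\F_\ell$, consider the formal sum
\[
S_\xi(x,c):=\sum_{y\in\F}\left[\left(x+\xi,\,y,\,c+\Tr(xy)\right)\right]\in\Z[X].
\]
Substituting $y\mapsto y-b$ and $y\mapsto\zeta y$, respectively, we find that
\begin{align}\label{eq action}
(a,b,z)\,S_\xi(x,c)=S_\xi\left(x+a,\,c+z-\Tr((x+a)b)\right),\qquad \sigma S_\xi(x,c)=S_{\zeta\xi}(\zeta x,c).
\end{align}
Put $\lambda:=S_1(0,0)$, and let $W$ be generated by $\sigma\lambda-\lambda$. Then (R3) holds, since $\sigma-1$ divides $\sigma^j-1$ in $\Z[\sigma]$. By \eqref{eq action}, every $G$-translate of $\sigma\lambda-\lambda$ has the form
\begin{align}\label{eq translates}
S_{\zeta\xi}(x,c)-S_\xi(x,c).
\end{align}

Define $\varepsilon\colon\F_\ell\to\Z$ by $\varepsilon(0):=1$, $\varepsilon(1):=-1$, and $\varepsilon(z):=0$ otherwise, and put
\[
w(x,y,z):=\begin{cases}\varepsilon(z)/n&\text{if }x\in\langle\zeta\rangle,\\ 0&\text{otherwise}.\end{cases}
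\]
This function is $\sigma$-invariant. Every $\langle\sigma\rangle$-orbit in its support has length $n$, which gives (R1). If $x\neq0$, then $y\mapsto c+\Tr(xy)$ takes each value in $\F_\ell$ equally often, and the values of $\varepsilon$ add up to zero. Therefore
\[
w\left(S_\xi(x,c)\right)=\begin{cases}\ell^f\varepsilon(c)/n&\text{if }x=0,\\ 0&\text{if }x\neq0.\end{cases}
\]
The right-hand side is independent of $\xi$. Thus $w$ vanishes on \eqref{eq translates}, and (R2) holds. Finally, $w(\lambda)=\ell^f/n$ has denominator $n$ because $\ell\nmid n$.
\end{proof}

\subsection{Construction of the fields}
We use the Grunwald--Wang Theorem for prime exponent, where the special case does not occur (see Chapter~X of \cite{AT}). It states that finitely many local Galois characters with values in $\F_\ell$, prescribed at distinct places of a number field $E$, are the restrictions of one character $\Gal(\overline E/E)\to\F_\ell$. It has the following well-known consequence.

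\begin{lemma}\label{lem embedding}
Let $E/k$ be a finite Galois extension with group $\Delta$, let $A$ be a finite $\F_\ell[\Delta]$-module, and let $S$ be a finite set of places of $k$. There is a Galois extension $E'/k$ containing $E$, with group $A\rtimes\Delta$ and $\Gal(E'/E)=A$, such that all places of $E$ above $S$ split completely in $E'$.
\end{lemma}

\begin{proof}
Every such module is a quotient of a free one, so we may assume that $A=\F_\ell[\Delta]^u$. Choose distinct primes $\fr_1,\dots,\fr_u\notin S$ of $k$ which split completely in $E$, and a prime $\fR_j$ of $E$ above each $\fr_j$. For each $j$, choose a character $\chi_j\colon\Gal(\overline E/E)\to\F_\ell$ which is nontrivial at $\fR_j$ and trivial at all other places above $S\cup\{\fr_1,\dots,\fr_u\}$. Restricting to the primes above the $\fr_j$, we see that the $u|\Delta|$ conjugates of the $\chi_j$ under $\Delta$ are linearly independent.

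Let $E'$ be the field which they cut out. It is Galois over $k$, and the places of $E$ above $S$ split completely in it. The module $\Gal(E'/E)$ is dual to a free $\F_\ell[\Delta]$-module of rank $u$, so it is isomorphic to $A$. The group extension splits, since $H^2(\Delta,A)=0$ for a free module $A$.
\end{proof}

We can now realize $G$ with the required inertia groups.

\begin{proof}[Proof of Theorem~\ref{thm powers}]
Let $t\geq1$. Choose distinct primes $q_1,\dots,q_t\equiv1\pmod{2n}$ which are unramified in $k$, and a prime $\fq_i$ of $k$ above each $q_i$. Let $\psi_i$ be a Dirichlet character of order $n$ modulo $q_i$. It is even, because $-1$ is an $n$-th power modulo $q_i$. Let $E$ be the compositum of $k$ with the field cut out by $\psi_1\cdots\psi_t$. Then $E/k$ is cyclic of degree $n$, it is totally ramified at each $\fq_i$, and the real places of $k$ split completely in it. We identify $\Gal(E/k)$ with $\langle\sigma\rangle$.

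The subgroups $A_1:=\{(x,0,0)\}$ and $A_2:=\{(0,y,z)\}$ of $\Gamma$ are elementary abelian $\ell$-groups, and
\[
G=A_2\rtimes\left(A_1\rtimes\langle\sigma\rangle\right).
\]
Apply Lemma~\ref{lem embedding} twice, with $S$ consisting of the $\fq_i$ and the real places. We obtain a Galois extension $\Omega/k$ with group $G$ such that $\Omega^\Gamma=E$ and the places of $E$ above $S$ split completely in $\Omega$.

At a prime above $\fq_i$, the decomposition group equals the inertia group and maps isomorphically onto $G/\Gamma$. As $\ell\nmid n$, it is conjugate to $\langle\sigma\rangle$ by the Schur--Zassenhaus Theorem. Hence there is a prime $\fQ_i\mid\fq_i$ with $D=I=\langle\sigma\rangle$.

Let $K_0$ be the fixed field of $\sigma$. It has degree $\ell^{2f+1}$ over $k$, and its embeddings into $\Omega$ form the $G$-set $X$. By Lemma~\ref{lem heisenberg}, all the $\fq_i$ are $(W,n)$-ramified for the same cyclic module $W$. Theorem~\ref{thm general} gives
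\[
\rk_n\Cl(K_0)\geq t-\ell^{2f+1}[k:\Q].
\]
Lemma~\ref{lem multiple}, with any prime $r$ unramified in $K_0$, yields a field of degree $d$ over $k$ which satisfies the same bound and in which the real places of $k$ split completely. Since $t$ is arbitrary, the theorem follows.
\end{proof}

\section{Explicit fields of degree ten}\label{sec example}

To illustrate Theorem~\ref{thm pairs}, we work out the smallest case, in which $k=\Q$, $n=3$, and $N=5$.

\begin{proposition}
Let $Q>1$ be a product of $t$ distinct odd primes. Then the polynomial $R_Q$ in \eqref{eq RQ} is irreducible, and the field $K$ generated by one of its roots satisfies $\rk_3\Cl(K)\geq t-6$.
\end{proposition}

\begin{proof}
Put $P(x):=x^5-x^3+Q$. This polynomial is irreducible modulo $2$. For a prime $q\mid Q$ it factors over $\Q_q$ into two linear factors and an Eisenstein cubic. So $q$ satisfies \eqref{eq type}, and the Galois group of $P$ contains a $3$-cycle. The group therefore contains $A_5$. The discriminant $Q^2(3125Q^2-108)$ is not a square, since its second factor is congruent to $2$ modulo $5$. Hence the Galois group is $S_5$.

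The function $P$ is positive on $[-1,\infty)$ and increasing on $(-\infty,-1]$, so it has exactly one real root. Complex conjugation is thus a double transposition, and it fixes two of the ten pairs of roots. It follows that the pair field $K$ has $s(K)=2+4=6$. Theorem~\ref{thm pairs} gives $\rk_3\Cl(K)\geq t-6$.

It remains to identify $K$. Let $u$ and $v$ be the sum and the product of the two roots in the pair defining $K$. If $u$ were rational, then all sums of two distinct roots would be equal, which is impossible. Since $S_2\times S_3$ is maximal in $S_5$, we get $K=\Q(u)$. Reducing $P$ modulo $x^2-ux+v$ gives
\[
v^2-\left(3u^2-1\right)v+u^4-u^2=0,\qquad Q=uv\left(u^2-1-2v\right).
\]
Eliminating $v^2$, we obtain $(5u^3-u)v=2u^5-2u^3-Q$. We multiply the first equation by $(5u^3-u)^2$ and substitute this expression. The result is $R_Q(u)=0$. As $u$ has degree $10$, the polynomial $R_Q$ is irreducible.
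\end{proof}

The ideal classes are also explicit. At a prime $\fQ$ above $q\mid Q$, two roots of $P$ are congruent to $1$ and $-1$ modulo $q$, and the other three have valuation $\frac13$. Hence the ideal of Lemma~\ref{lem ideal} is
\[
\fb_q=(q,\,u-1)\,(q,\,u+1)^{-1}.
\]
If $Q$ is the product of the first $r+6$ odd primes, then the classes of these ideals generate a subgroup of $\Cl(K)$ of $3$-rank at least $r$.

\begin{thebibliography}{99}
\bibitem{AT} E.~Artin and J.~Tate, \emph{Class field theory}, W.~A.~Benjamin, New York (1968).
\bibitem{BG} Y.~Bilu and J.~Gillibert, \emph{Chevalley--Weil theorem and subgroups of class groups}, Israel J. Math. \textbf{226} (2018), 927--956.
\bibitem{Brauer} R.~Brauer, \emph{Beziehungen zwischen Klassenzahlen von Teilk\"orpern eines galoisschen K\"orpers}, Math. Nachr. \textbf{4} (1951), 158--174.
\bibitem{Brumer} A.~Brumer, \emph{Ramification and class towers of number fields}, Michigan Math. J. \textbf{12} (1965), 129--131.
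\bibitem{BS} A.~Brumer and J.~Silverman, \emph{The number of elliptic curves over $\Q$ with conductor $N$}, Manuscripta Math. \textbf{91} (1996), 95--102.
\bibitem{CS} I.~Connell and D.~Sussman, \emph{The $p$-dimension of class groups of number fields}, J. London Math. Soc. (2) \textbf{2} (1970), 525--529.
\bibitem{GL1} J.~Gillibert and A.~Levin, \emph{Pulling back torsion line bundles to ideal classes}, Math. Res. Lett. \textbf{19} (2012), 1171--1184.
\bibitem{GL2} J.~Gillibert and A.~Levin, \emph{Elliptic surfaces over $\mathbb{P}^1$ and large class groups of number fields}, Int. J. Number Theory \textbf{15} (2019), 2151--2162.
\bibitem{GA} C.~Gonz\'alez-Avil\'es, \emph{Chevalley's ambiguous class number formula for an arbitrary torus}, Math. Res. Lett. \textbf{15} (2008), 1149--1165.
\bibitem{Levin} A.~Levin, \emph{Ideal class groups, Hilbert's irreducibility theorem, and integral points of bounded degree on curves}, J. Th\'eor. Nombres Bordeaux \textbf{19} (2007), 485--499.
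\bibitem{LYW} A.~Levin, S.~Yan, and L.~Wiljanen, \emph{Quadratic fields with a class group of large $3$-rank}, Acta Arith. \textbf{197} (2021), 275--292.
\bibitem{Mestre} J.-F.~Mestre, \emph{Corps quadratiques dont le $5$-rang du groupe des classes est $\geq3$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{315} (1992), 371--374.
\bibitem{Nakano} S.~Nakano, \emph{On ideal class groups of algebraic number fields}, J. Reine Angew. Math. \textbf{358} (1985), 61--75.
\bibitem{RZ} P.~Roquette and H.~Zassenhaus, \emph{A class rank estimate for algebraic number fields}, J. London Math. Soc. \textbf{44} (1969), 31--38.
\bibitem{Serre} J.-P.~Serre, \emph{Local fields}, Graduate Texts in Mathematics \textbf{67}, Springer-Verlag, New York (1979).
\bibitem{Yamamoto} Y.~Yamamoto, \emph{On unramified Galois extensions of quadratic number fields}, Osaka J. Math. \textbf{7} (1970), 57--76.
\end{thebibliography}

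\end{document}
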